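\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ci}{\perp\!\!\!\perp}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A Near-Optimal Test for Irreducible Interactions of Any Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many observations are needed to test whether the dependence among several variables can be explained by interactions of lower order. For three variables with $k$ levels each, testing that the joint distribution is a product of pairwise functions, against all alternatives at total variation distance $\eps$, takes $(k^2/\eps^2)^{1+o(1)}$ observations. For $D$ variables and interactions of order at most $r$, with $2\le r<D$, the exponent of $k$ is $\max(r,D/2)$. The upper bound comes from a test that applies to every log-linear model. With $d$ parameters and $N$ cells it uses $\tilde O((d+\sqrt N)/\eps^2)$ observations, and it places no condition on the cell probabilities. The test rests on a maximum likelihood estimator in which the observations carry random complex weights, chosen so that the estimation error is a martingale. The lower bound shows that for $r\ge D/2$, testing the model is essentially as hard as learning it.
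\end{abstract}

\section{Introduction}

Interaction among three or more variables has been formalized in two ways \cite{Darroch}. The additive notion of Lancaster and Streitberg \cite{Lancaster,Streitberg} is a signed measure that vanishes when the variables split into independent groups. Sejdinovic, Gretton and Bergsma \cite{SGB} turned it into a kernel test for three variables, and their approach has since been extended to higher orders \cite{Liu23,Liu25,Guella}. The multiplicative notion of Bartlett \cite{Bartlett,Birch} asks whether
\begin{equation}\label{eq:bartlett}
p(x,y,z)=f(x,y)\,g(y,z)\,h(x,z)
\end{equation}
for some functions $f,g,h$. This is the hypothesis to reject if one wishes to claim that an interaction is \emph{irreducible}, in the sense that no pairwise model accounts for it. It underlies log-linear analysis of contingency tables and the connected information used in neuroscience \cite{Schneidman}. An additive test does not address it: if $X=Y=Z$ is Bernoulli with mean $1/3$, then \eqref{eq:bartlett} holds and the Lancaster measure is non-zero.

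Testing \eqref{eq:bartlett} is difficult when the variables have many levels and most cells of the table are empty. The chi-squared approximation then fails, and the maximum likelihood estimator need not exist \cite{FR}. Asymptotic results for sparse tables require regularity of the cell probabilities, or an estimator in closed form \cite{Haberman,Koehler}. Exact conditional tests \cite{DS} are always valid, but for \eqref{eq:bartlett} they rely on Markov bases that can be arbitrarily complicated \cite{DO}, and we know of no uniform guarantee on their power. Minimax sample sizes are available for independence \cite{ADK,DK}, for conditional independence \cite{CDKS} and for sparse Bayesian networks \cite{Arora}. All of these models are products of conditional probability tables, which can be estimated by counting. Model \eqref{eq:bartlett} is the simplest one without such a form, and to our knowledge the sample size needed to test it has not been determined.

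We determine this sample size up to lower order factors, for interactions of every order. Our first result is a test for an arbitrary log-linear model with $d$ parameters on $N$ cells. It has finite-sample level and uses
\[
O\big((\sqrt N+d\cdot\mathrm{polylog})/\eps^2\big)
\]
observations (Theorem \ref{thm:upper}). Thus testing fit costs no more, up to logarithms, than learning the model plus testing a single fully specified distribution. Our second result is a matching lower bound (Theorem \ref{thm:main}). For $D$ variables with $k$ levels, and the hypothesis that all interactions of order above $r\ge2$ vanish, the sample size is
\[
\big(k^{\max(r,D/2)}/\eps^2\big)^{1+o(1)}.
\]

The first result does not follow by plugging in an estimate that is accurate in Kullback--Leibler divergence. Identity tests that tolerate such errors need almost $N$ observations \cite{DKW}, because a few underestimated cells produce collisions that mimic an alternative. One needs accuracy in the chi-squared sense \cite{ADK}, at least on a known set carrying most of the mass \cite{Arora}. We obtain multiplicative accuracy in every cell of such a set, from a number of observations nearly linear in $d$. The usual expansion of the maximum likelihood estimator asks for $n\gg d^2$ \cite{Portnoy}. We avoid that requirement by cancelling the bias to all orders with complex weights. Complex noise has long been used to remove bias in Gaussian measurement error models \cite{Stefanski}. Our weights need neither Gaussian noise nor knowledge of its covariance.

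Section \ref{sec:models} defines the interaction models, and Section \ref{sec:weights} introduces the estimator. Section \ref{sec:tests} describes the test, then treats three variables and the case $D>3$. All proofs are in Appendix \ref{app:proofs}.

\section{Interaction models}\label{sec:models}

Let $\cC$ be a set of $N$ cells. To each cell we attach a feature vector $\phi_c\in\mathbb Z^d$ with $\|\phi_c\|_2\le R$. We assume that the constant function $1$ has the form $c\mapsto\theta\cdot\phi_c$. After dropping redundant coordinates, $d\le N$.

\begin{defn}
(\textbf{Log-linear model}) Let $\cM^\circ$ be the set of probability vectors of the form $p_c=\exp(\theta\cdot\phi_c)$ with $\theta\in\mathbb R^d$. The \emph{log-linear model} $\cM$ is the closure of $\cM^\circ$. Its \emph{sample complexity} $n^*(\cM,\eps)$ is the least $n$ for which some randomized test, given $n$ i.i.d.\ observations from $p$, rejects with probability at most $1/3$ whenever $p\in\cM$, and with probability at least $2/3$ whenever $\TV(p,\cM)\ge\eps$.
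\end{defn}

Our main example is the model $\cM_{D,r}(k)$ on $\cC=\{1,\dots,k\}^D$, in which $\log p$ is a sum of functions of at most $r$ coordinates each. Its features are the indicators of the cells of the $r$-dimensional margins, so that
\begin{equation}\label{eq:params}
N=k^D,\qquad d\le\tbinom Dr k^r,\qquad R^2\le\tbinom Dr .
\end{equation}
The case $r=1$ is total independence, and $\cM_{3,2}(k)$ is the closure of \eqref{eq:bartlett}. Since we take closures, $\cM_{D,r}(k)$ contains every probability vector that is a product of \emph{non-negative} functions of at most $r$ coordinates.

Some restriction on the resolution of the variables is unavoidable. Every density with $X\ci Y\,|\,Z$ satisfies \eqref{eq:bartlett}. By the theorem of Shah and Peters \cite{SP}, a test that is valid for all such densities has no power against any density; see also \cite{Sutherland}. We fix the number of levels and assume nothing else.

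\section{Complex weights}\label{sec:weights}

A cell whose feature vector points in a rarely observed direction cannot be estimated well. We therefore begin by setting such cells aside. For a measure $\mu$ on $\cC$ and $S\subseteq\cC$, write
\[
\Sigma_\mu(S)=\sum_{c\in S}\mu_c\,\phi_c\phi_c^\top .
\]

\begin{defn}
(\textbf{Stable set}) A set $S$ is \emph{$(\mu,K)$-stable} if $\phi_c\phi_c^\top\preceq K\,\Sigma_\mu(S)$ for all $c\in S$.
\end{defn}

Large stable sets exist by the outlier removal argument of Dunagan and Vempala \cite{DV}. We need to find, from few observations, a set that is stable for the \emph{unknown} distribution. Put $\Lambda_\delta=\log(eNR/\delta)$.

\begin{prop}[Finding a stable set]\label{prop:stable}
Let $0<\delta<1$ and $K=12e^4d\Lambda_\delta/\delta$. There is a procedure which, given $O(d\Lambda_\delta^5/\delta)$ observations from any distribution $p$ on $\cC$, returns a set $G$ such that, with probability at least $0.95$, $G$ is $(p,K)$-stable and $p(G)\ge1-\delta$.
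\end{prop}

We next estimate $p$ on $G$. Let $\omega=2e^{i\vartheta}$, where $\vartheta$ has density $(1+\cos\vartheta)/2\pi$ on $[-\pi,\pi]$. Then $\EE\omega=1$, and $\EE\omega^j=0$ for every $j\ge2$. Consequently
\begin{equation}\label{eq:omega}
\EE f(\omega)=f(0)+f'(0)
\end{equation}
for every $f$ holomorphic near the disc $|\zeta|\le2$. On average, an observation with weight $\omega$ acts on a holomorphic statistic through its linear term only.

Draw a $\Poi(n)$ number of observations $X_i$, and give them independent weights $\omega_i$ with this law. The estimator $\hat\theta\in\mathbb C^d$ solves the weighted likelihood equation
\begin{equation}\label{eq:mle}
\sum_{c\in G}e^{\hat\theta\cdot\phi_c}\phi_c=\frac1n\sum_{i:\,X_i\in G}\omega_i\,\phi_{X_i},
\qquad |\Im\hat\theta\cdot\phi_c|<\frac\pi2\quad(c\in G).
\end{equation}

\begin{prop}[Accuracy in every cell]\label{prop:est}
Let $p\in\cM^\circ$, let $G$ be $(p,K)$-stable, and let $n\ge300K$ and $0<s\le1/2$. All solutions of \eqref{eq:mle} give the same error $u(c)=\hat\theta\cdot\phi_c-\log p_c$ on $G$. There is an event $\mathcal E$ with
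\[
\Pr(\mathcal E)\ge1-4N\exp\Big(-\frac{ns^2}{2400K}\Big),
\]
on which a solution exists and $\max_{c\in G}|u(c)|<s$. Moreover,
\[
\EE\Big[1_{\mathcal E}\sum_{c\in G}p_c|u(c)|^2\Big]\le\frac{144\,d}{n}.
\]
\end{prop}

Together, the two Propositions estimate any $p\in\cM^\circ$ to within a factor $e^{\pm s}$ in every cell of a known set of mass $1-\delta$, using $\tilde O(d/(\delta s^2))$ observations. Individual cells of this set may have arbitrarily small expected counts.

\section{Interaction tests}\label{sec:tests}

\textbf{Notational remarks:} For non-negative vectors we write $\KL(q\|m)=\sum_c\{q_c\log(q_c/m_c)-q_c+m_c\}$. Throughout, $0<\eps<1$. Constants are absolute, except in statements about $\cM_{D,r}(k)$, where they may depend on $D$.

\subsection{General log-linear test}

The test has four steps. Steps 1, 2 and 4 use independent samples.
\begin{enumerate}
\item Obtain $G$ from Proposition \ref{prop:stable}, with $\delta=\eps^2/50$.
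\item Solve \eqref{eq:mle} with $n=C_2K\Lambda_\delta$, and reject if there is no solution. Otherwise put $q_c=\exp(\Re\hat\theta\cdot\phi_c)$ for $c\in G$, and $q_c=0$ for $c\notin G$.
\item Reject if $\min_{m\in\cM}\KL(q\|m)>\eps^2/16$.
\item Draw a $\Poi(n')$ number of observations, with $n'=C_3\sqrt N/\eps^2$, and let $Y_c$ be the cell counts. Reject if
\[
W=\frac1{n'^2}\sum_{c\in G}\frac{(Y_c-n'q_c)^2-Y_c}{q_c+1/N}>\frac{\eps^2}6 .
\]
\end{enumerate}
The statistic in Step 4 is adapted from \cite{ADK}. Step 3 is needed because a distribution can be log-linear on $G$ without being close to $\cM$.

\begin{thm}[Testing any log-linear model]\label{thm:upper}
For large enough absolute constants $C_2$ and $C_3$, the test has both error probabilities below $1/3$, and
\[
n^*(\cM,\eps)=O\left(\frac{\sqrt N+d\log^5(eNR/\eps)}{\eps^2}\right).
\]
\end{thm}

A majority vote over $O(\log(1/\alpha))$ repetitions reduces both error probabilities to $\alpha$. No Markov basis is required. Step 1 consists of linear algebra, and Step 3 is a convex problem in $\theta$. Equation \eqref{eq:mle} is the saddle point condition for
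\[
\Re\Big\{\sum_{c\in G}e^{\theta\cdot\phi_c}-\frac1n\sum_{i:\,X_i\in G}\omega_i\,\theta\cdot\phi_{X_i}\Big\},
\]
which is convex in $\Re\theta$ and concave in $\Im\theta$ on the stated domain.

\subsection{Three-variable tests}

For the hypothesis \eqref{eq:bartlett}, Theorem \ref{thm:upper} gives a sample size of $\tilde O(k^2/\eps^2)$, although the table has $k^3$ cells. One might hope to do better, since each of the other three-variable hypotheses in Table \ref{tab:three} can be tested with $o(k^2)$ observations, and two of them have about $k^2$ parameters. Theorem \ref{thm:main} below shows that no polynomial improvement is possible.

\begin{table}[ht]
\caption{\label{tab:three}Exponent of $k$ in the sample complexity, for three variables with $k$ levels and small $\eps$}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
hypothesis & parameters & exponent & source\\
\hline\hline
total independence & $\asymp k$ & $3/2$ & \cite{ADK,DK}\\
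\hline
$(X,Y)\ci Z$ & $\asymp k^2$ & $5/3$ & \cite{DK}\\
\hline
$X\ci Y\,|\,Z$ & $\asymp k^2$ & $7/4$ & \cite{CDKS}\\
\hline
no three-variable interaction & $\asymp k^2$ & $2$ (as $\eps\to0$) & Theorem \ref{thm:main}\\
\hline
\end{tabular}
\end{table}

The obstruction is that \eqref{eq:bartlett} contains very steep constraints. There is a table with $O(\log L)$ non-empty cells on which the model reduces to $y=x^L$, where $x$ and $y$ are two of the entries and the others equal one (Appendix \ref{app:table}). For large $L$ this curve has a sharp corner, and mixtures of points on the curve can imitate a point off it. A $k\times k\times k$ table holds $k^{2-o(1)}$ unrelated copies of this structure.

\subsection{Interaction for $D>3$}

The same construction gives the result for every order, with three variables as the case $D=3$, $r=2$.

\begin{thm}[Sample complexity of interaction testing]\label{thm:main}
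Fix $2\le r<D$ and $0<\gamma<1$. There are $k_0$ and $\eps_0>0$, depending only on $D$ and $\gamma$, and $c,C>0$, depending only on $D$, such that for all $k\ge k_0$ and $\eps\le\eps_0$,
\[
\max\left\{\Big(\frac{k^r}{\eps^2}\Big)^{1-\gamma},\ \frac{c\,k^{D/2}}{\eps^2}\right\}
\le n^*\big(\cM_{D,r}(k),\eps\big)
\le C\,\frac{k^{D/2}+k^r\log^5(k/\eps)}{\eps^2}.
\]
\end{thm}

Hence $n^*=(k^{\max(r,D/2)}/\eps^2)^{1+o(1)}$ as $k\to\infty$ and $\eps\to0$, at any relative speed. When $r<D/2$ and $\eps$ is at least an inverse polynomial in $k$, the bounds agree up to a constant, and the unknown interactions of order $r$ cost nothing. When $r\ge D/2$, the sample size is essentially the number of parameters divided by $\eps^2$, as it is for learning.

\section{Conclusions}

We have given a test of fit for all log-linear models that is valid in sparse tables, and shown that its sample size has the optimal exponent for interactions of every order. Three limitations remain. The lower bound for $r>D/2$ is sharp only up to a factor $(k/\eps)^{o(1)}$, and its range of $\eps$ depends on $\gamma$. Its distributions have many empty cells, so a smaller exponent may be possible when all cell probabilities are comparable. Finally, the constants in the test are not optimized, and we have not studied its numerical performance.

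\appendix

\section{Proofs}\label{app:proofs}

The standard results used below are stated in Appendix \ref{app:tools}.

\subsection{Proof of Proposition \ref{prop:stable}}

A union of $(\mu,K)$-stable sets is stable. Every $G\subseteq\cC$ therefore has a largest stable subset, which we denote by $\core(\mu,K,G)$. It increases with $K$ and with $G$. It can be computed by \emph{peeling}: while the current set $S$ contains a cell with $\phi_c\phi_c^\top\not\preceq K\Sigma_\mu(S)$, delete that cell. No member of a stable subset is ever deleted.

The first Lemma is a determinant argument in the style of \cite{DV,WY}.

\begin{lem}\label{lem:large}
If $K_0=4d\Lambda_\delta/\delta$, then $p(\core(p,K_0,\cC))\ge1-\delta$.
\end{lem}

\begin{proof}
Let $S_0=\{c:p_c\ge\delta/2N\}$, so that $p(S_0)\ge1-\delta/2$. Let $U$ be the span of its feature vectors, with dimension $d_0$. Peel $S_0$, writing $S_j=S_{j-1}\setminus\{c_j\}$. For each $j$ there is a vector $v$ with
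\begin{equation}\label{eq:peel}
(v\cdot\phi_{c_j})^2>K_0\,v^\top\Sigma_p(S_{j-1})v .
\end{equation}
In particular $p_{c_j}<1/K_0$. Call $c_j$ \emph{critical} if its deletion reduces the span. There are at most $d$ critical cells, so their total mass is at most $d/K_0$.

Let $E_j$ be the set of critical cells among $c_1,\dots,c_j$, and put $\tilde\Sigma_j=\Sigma_p(S_j\cup E_j)$. This matrix is invertible on $U$, and it does not change at a critical step. The feature vectors of $E_{j-1}$ are linearly independent modulo the span of those of $S_{j-1}$. We may therefore choose $v$ in \eqref{eq:peel} orthogonal to them, which gives $\phi_{c_j}^\top\tilde\Sigma_{j-1}^{-1}\phi_{c_j}>K_0$. At a non-critical step, with determinants taken on $U$,
\[
\det\tilde\Sigma_j=\big(1-p_{c_j}\phi_{c_j}^\top\tilde\Sigma_{j-1}^{-1}\phi_{c_j}\big)\det\tilde\Sigma_{j-1}
\le e^{-K_0p_{c_j}}\det\tilde\Sigma_{j-1}.
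\]
The initial determinant is at most $R^{2d_0}$. The final one is at least $(\delta/2N)^{d_0}$, because the Gram determinant of independent integer vectors is a positive integer. The total mass peeled is thus at most
\[
\frac d{K_0}\Big(1+\log\frac{2NR^2}\delta\Big)\le\frac{2d\Lambda_\delta}{K_0}=\frac\delta2 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:sandwich}
Fix $G\subseteq\cC$, $K'>0$ and $\rho=1+\eta$ with $0<\eta\le1$. Let $\mu$ be the empirical distribution of $m$ draws from $p$. Except with probability $3N\exp(-\eta^2m/12K')$,
\[
\core(p,K'/\rho,G)\subseteq\core(\mu,K',G)\subseteq\core(p,K'\rho,G).
\]
\end{lem}

\begin{proof}
Let $S=\core(p,K'/\rho,G)$. Apply the matrix Chernoff bound on the range of $\Sigma_p(S)$, after whitening. Except with probability $2d\exp(-\eta^2m/12K')$, we have $\Sigma_\mu(S)\succeq(1-\eta/2)\Sigma_p(S)\succeq\Sigma_p(S)/\rho$. Then $S$ is $(\mu,K')$-stable, which is the first inclusion.

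For the second, peel $G$ with respect to $(p,K'\rho)$, in a way that does not depend on the sample. Let $c_j$ be deleted from the set $G^{(j)}$. There is $v_j$ with $v_j\cdot\phi_{c_j}=1$ and $v_j^\top\Sigma_p(G^{(j)})v_j<1/(K'\rho)$. Put
\[
f_j(c)=\min\{1,(v_j\cdot\phi_c)^2\}\,1\{c\in G^{(j)}\}.
\]
By the scalar Chernoff bound, $\sum_c\mu_cf_j(c)<1/K'$ for all $j$, except with probability $N\exp(-\eta^2m/6K')$.

Suppose that this holds, and that some $(\mu,K')$-stable set $S\subseteq G$ contains a deleted cell. Let $c_j$ be the first such cell, so that $S\subseteq G^{(j)}$. Put $b=\max_{c\in S}(v_j\cdot\phi_c)^2\ge1$. Stability gives
\[
\frac1{K'}\le\sum_{c\in S}\mu_c\frac{(v_j\cdot\phi_c)^2}b\le\sum_c\mu_cf_j(c),
\]
which is a contradiction.
\end{proof}

A set lying between two stable sets need not be stable. We close the gap by repeating the step with random thresholds. Let
\[
T=\lceil C_1\Lambda_\delta\rceil,\qquad\rho=1+1/T,\qquad K_t=\rho^{4t}K_0,\qquad m=\lceil K_0T^3\rceil .
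\]
Note that $K_T\le e^4K_0$. Start from $G_0=\cC$. In round $t=0,\dots,T-1$, choose $K'\in\{K_t\rho,\,K_t\rho^3\}$ by a fair coin, draw a fresh empirical distribution $\mu$ of size $m$, and put $G_{t+1}=\core(\mu,K',G_t)$. Finally, draw one more $\mu$ and return $G=\core(\mu,2K_T,G_T)$. The total number of observations is $(T+1)m=O(d\Lambda_\delta^5/\delta)$.

For the analysis, put $S_0=\core(p,K_0,\cC)$ and $S_{t+1}=\core(p,K'/\rho,G_t)$. Each $S_t$ is $(p,K_t)$-stable. Let $\mathcal A_t$ be the event that Lemma \ref{lem:sandwich} applies in the first $t$ rounds. On $\mathcal A_t$ we have $S_0\subseteq\dots\subseteq S_t\subseteq G_t$. On $\mathcal A_{t+1}$, depending on the coin, $G_{t+1}\setminus S_{t+1}$ is contained in one of
\[
\core(p,K_t\rho^2,G_t)\setminus\core(p,K_t,G_t),\qquad
\core(p,K_t\rho^4,G_t)\setminus\core(p,K_t\rho^2,G_t).
\]
These are disjoint subsets of $G_t\setminus S_t$. By induction,
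\[
\EE\big[1_{\mathcal A_T}\,p(G_T\setminus S_T)\big]\le2^{-T}.
\]

Consider the event that $\mathcal A_T$ holds, that the last sample has no point in $G_T\setminus S_T$, and that $\frac12\Sigma_p(S_T)\preceq\Sigma_\mu(S_T)\preceq\frac32\Sigma_p(S_T)$. Its complement has probability at most
\[
3N(T+1)\exp(-T/12e^4)+m2^{-T}.
\]
Since $N/\delta\le e^{\Lambda_\delta}$, this is below $0.05$ for a large absolute constant $C_1$.

On this event $S_T$ is $(\mu,2K_T)$-stable. Hence $G\supseteq S_T\supseteq S_0$, and $p(G)\ge1-\delta$ by Lemma \ref{lem:large}. For $c\in G$,
\[
\phi_c\phi_c^\top\preceq2K_T\Sigma_\mu(G_T)=2K_T\Sigma_\mu(S_T)\preceq3K_T\Sigma_p(S_T)\preceq K\,\Sigma_p(G).\qquad\qed
\]

\subsection{Proof of Proposition \ref{prop:est}}

Give complex functions on $G$ the inner product $\langle f,g\rangle=\sum_{c\in G}p_cf(c)\overline{g(c)}$ and the norm $\|\cdot\|$. Let $V$ be the subspace of functions $c\mapsto\theta\cdot\phi_c$ with $\theta\in\mathbb C^d$, and let $\Pi$ be the orthogonal projection onto $V$. It has a real symmetric reproducing kernel $\kappa_x(c)=\kappa(x,c)$, so that $\Pi f(c)=\sum_xp_x\kappa(x,c)f(x)$. By stability, and because $1\in V$,
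\begin{equation}\label{eq:kernel}
\|v\|_\infty\le\sqrt K\|v\|\ \ (v\in V),\qquad
\|\kappa_x\|^2\le K,\qquad
\sum_xp_x\|\kappa_x\|^2\le d,\qquad
\sum_xp_x\kappa_x=1 .
\end{equation}

Give the observations independent uniform arrival times $t_i\in[0,1]$, and define
\[
\Psi(u)=\Pi(e^u-1),\qquad
Z_t=\frac1n\sum_{i:\,t_i\le t,\ X_i\in G}\omega_i\kappa_{X_i}-t .
\]
Since $\log p\in V$, equation \eqref{eq:mle} states that $\Psi(u)=Z_1$, with $u$ in the convex set $\mathcal U=\{u\in V:\|\Im u\|_\infty<\pi/2\}$. For $u,u'\in\mathcal U$,
\begin{equation}\label{eq:mono}
\Re\langle\Psi(u)-\Psi(u'),u-u'\rangle
=\sum_cp_c|u(c)-u'(c)|^2\int_0^1\Re e^{(1-b)u'(c)+bu(c)}\,db .
\end{equation}
The integrand is positive. Thus $\Psi$ is injective on $\mathcal U$, which proves uniqueness. For the same reason its derivative $h\mapsto\Pi(e^uh)$ is invertible, so $\Psi$ has a holomorphic inverse $F$ on the open set $\Psi(\mathcal U)$.

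If $\|u\|_\infty,\|u'\|_\infty\le1$, the integrand in \eqref{eq:mono} is at least $e^{-1}\cos1>1/6$. In particular, for such $u$, the inverse $A_u:V\to V$ of $h\mapsto\Pi(e^uh)$ has norm at most $6$.

We first bound the effect of one observation.

\begin{lem}\label{lem:step}
Let $u\in V$ with $\|u\|_\infty\le1/2$, and let $|\zeta|\le2$. For each $x\in G$, the point $\Psi(u)+\zeta\kappa_x/n$ lies in $\Psi(\mathcal U)$. The increments $h_x=F(\Psi(u)+\zeta\kappa_x/n)-u$ satisfy
\[
\|h_x\|\le\frac{12\|\kappa_x\|}n,\qquad
\|h_x\|_\infty\le\frac{12K}n,\qquad
\max_{c\in G}\sum_{x\in G}p_x|h_x(c)|^2\le\frac{576K}{n^2}.
\]
\end{lem}

\begin{proof}
Let $b=1/(2\sqrt K)$. If $h\in V$ and $\|h\|\le b$, then $\|u+h\|_\infty\le1$. On the sphere $\|h\|=b$, by \eqref{eq:mono},
\[
\Re\big\langle\Psi(u+h)-\Psi(u)-\zeta\kappa_x/n,\ h\big\rangle\ge b^2/6-2b\sqrt K/n\ge0 .
\]
Brouwer's theorem gives a solution $h_x$ in the ball. Using \eqref{eq:mono} again, $\|h_x\|\le6\|\zeta\kappa_x/n\|$. With \eqref{eq:kernel}, this proves the first two bounds.

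For the third, rewrite the equation for $h_x$ as
\[
h_x=\frac\zeta nA_u\kappa_x-A_u\Pi\big(e^u(e^{h_x}-1-h_x)\big).
\]
Fix $c$. The functional $f\mapsto(A_u\Pi f)(c)$ has norm at most $6\sqrt K$. It therefore equals $\sum_yp_ya(y)f(y)$ for some function $a$ with $\|a\|^2\le36K$. The first term above, evaluated at $c$, is $\zeta(\Pi a)(x)/n$. Its squared norm as a function of $x$ is at most $144K/n^2$.

Since $|e^u(e^{h_x}-1-h_x)|\le2|h_x|^2$, the Cauchy--Schwarz inequality bounds the squared modulus of the second term by
\[
4\,\|h_x\|^2\sum_yp_y|a(y)|^2|h_x(y)|^2 .
\]
Let $Q$ be the maximum in the statement. Sum over $x$ with weights $p_x$, and maximize over $c$, to obtain
\[
Q\le\frac{288K}{n^2}+8\cdot\frac{144K}{n^2}\cdot36K\cdot Q .
\]
For $n\ge300K$ the coefficient of $Q$ on the right is below $1/2$, and the bound follows.
\end{proof}

Let $\tau$ be the first time at which $Z_t$ leaves the open set $\Psi(\{u\in V:\|u\|_\infty<1/2\})$, with $\tau=\infty$ if it does not leave. By Lemma \ref{lem:step}, the process $u_t=F(Z_{t\wedge\tau})$ is well defined, and $u_0=0$. If $\tau\le1$, then $\|u_\tau\|_\infty\ge1/2$.

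Before $\tau$, and between arrivals, $u_t$ moves with velocity $-A_{u_t}1$. Arrivals at $x\in G$ occur at rate $np_x$, and cause the jump $h_x$ with $\zeta=\omega$. As a function of $\zeta$, this jump is holomorphic near the disc $|\zeta|\le2$. It vanishes at $0$, with derivative $A_{u_t}\kappa_x/n$. By \eqref{eq:omega} and \eqref{eq:kernel}, the jumps have compensator rate
\[
\sum_xnp_x\,\EE h_x=A_{u_t}\sum_xp_x\kappa_x=A_{u_t}1 .
\]
This cancels the drift exactly. Hence $u_t$ is a compensated sum of bounded jumps, and is a martingale.

By Lemma \ref{lem:step}, the real and imaginary parts of $u_t(c)$ have jumps at most $12K/n$, and predictable quadratic variation at most $576K/n$ on $[0,1]$. Apply the martingale inequality to both parts, with both signs, at level $s/\sqrt2$. A union bound over $c$ gives
\[
\Pr\Big(\sup_{t\le1}\|u_t\|_\infty\ge s\Big)\le4N\exp\Big(-\frac{ns^2}{2400K}\Big).
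\]
Let $\mathcal E$ be the complementary event. On $\mathcal E$ we have $\tau>1$, so $u_1$ solves $\Psi(u)=Z_1$. Finally, the martingale isometry gives
\[
\EE\|u_1\|^2\le\sum_xnp_x\,\frac{144\|\kappa_x\|^2}{n^2}\le\frac{144\,d}n .\qquad\qed
\]

\subsection{Proof of Theorem \ref{thm:upper}}

Condition on $G$ and $q$. Put $b_c=q_c+1/N$ and $\Delta=\sum_{c\in G}(p_c-q_c)^2/b_c$. The counts $Y_c$ are independent Poisson variables, so $\EE W=\Delta$ and
\[
\operatorname{Var}W=\sum_{c\in G}\frac1{b_c^2}\left(\frac{2p_c^2}{n'^2}+\frac{4p_c(p_c-q_c)^2}{n'}\right)
\le\frac{4N(1+\Delta)}{n'^2}+\frac{4(\Delta+\sqrt N\Delta^{3/2})}{n'} .
\]
Here we used $p_c\le b_c+|p_c-q_c|$, $b_c\ge1/N$ and $|p_c-q_c|/b_c\le\sqrt{N\Delta}$. For $C_3\ge1$ the variance is at most $16\max(\Delta,\eps^2)^2/C_3$. By Chebyshev's inequality, for large $C_3$, Step 4 accepts with probability at least $0.95$ if $\Delta\le\eps^2/25$. It rejects with probability at least $0.95$ if $\Delta\ge\eps^2/3$.

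Suppose that $p\in\cM^\circ$. Apply Propositions \ref{prop:stable} and \ref{prop:est}, with $s=1/2$, and Markov's inequality. For large $C_2$, with probability at least $0.9$, we have $p(G)\ge1-\delta$ and $q_c=p_ce^{v_c}$ on $G$, where $|v_c|\le1/2$ and $\sum_Gp_cv_c^2\le\delta$. Then
\begin{align*}
\KL(q\|p)&=p(\cC\setminus G)+\sum_{c\in G}p_c(v_ce^{v_c}-e^{v_c}+1)\le2\delta=\eps^2/25,\\
\Delta&\le\sum_{c\in G}4p_c\sinh^2(v_c/2)\le2\delta=\eps^2/25 .
\end{align*}
So the test accepts with probability at least $0.85$.

Suppose instead that $\TV(p,\cM)\ge\eps$. With probability at least $0.95$ we have $p(G)\ge1-\delta$, since Proposition \ref{prop:stable} holds for every $p$. If Step 4 is reached, some $m\in\cM$ satisfies
\[
\|\sqrt q-\sqrt m\|_2^2\le\KL(q\|m)\le\eps^2/16 .
\]
Hence $\|\sqrt q\|_2\le5/4$ and $\|q-m\|_1\le9\eps/16$. It follows that $\sum_Gb_c\le3$ and
\[
\sum_{c\in G}|p_c-q_c|\ge2\eps-9\eps/16-\delta\ge\eps .
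\]
By the Cauchy--Schwarz inequality, $\Delta\ge\eps^2/3$. So the test rejects with probability at least $0.9$.

To obtain a fixed sample size, stop and accept if either Poisson sample size exceeds twice its mean. For large constants this has probability below $0.05$. The total sample size is then $O(d\Lambda_\delta^5/\delta+K\Lambda_\delta+\sqrt N/\eps^2)$, as claimed. The rejection probability is a polynomial in $p$, so the bound on the level extends from $\cM^\circ$ to $\cM$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

The upper bound follows from Theorem \ref{thm:upper} and \eqref{eq:params}. Write $\cM=\cM_{D,r}(k)$. Both lower bounds use the following standard reduction.

\begin{lem}\label{lem:reduce}
Consider two priors on non-negative vectors $w$ with $\|w\|_1\ge w_0$. Suppose that $w/\|w\|_1\in\cM$ always under the first, and that $\TV(w/\|w\|_1,\cM)\ge\eps$ with probability at least $0.99$ under the second. Suppose also that $\lambda w_0\ge400$, and that the two resulting laws of independent $\Poi(\lambda w_c)$ counts are within total variation $0.1$. Then $n^*(\cM,\eps)>\lambda w_0/2$.
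\end{lem}

\begin{proof}
Given $w$ and their total, the counts form an i.i.d.\ sample from $w/\|w\|_1$. The total is at least $\lambda w_0/2$ with probability at least $0.99$. A test with at most that sample size would reject with probability below $0.35$ under the first prior, and above $0.65$ under the second.
\end{proof}

We also use the identity
\begin{equation}\label{eq:poi}
\int\frac{d\Poi(a)\,d\Poi(a')}{d\Poi(a_0)}=\exp\Big(\frac{(a-a_0)(a'-a_0)}{a_0}\Big).
\end{equation}
To bound the distance from $w/\|w\|_1$ to $\cM$, it suffices to bound $\|w-m\|_1$ from below over all positive $m$ whose logarithm is a sum of functions of at most $r$ coordinates. We call such $m$ \emph{admissible}.

\paragraph{The bound $k^{D/2}/\eps^2$.}
This is the construction of Paninski \cite{Paninski}. Pair up consecutive levels of each variable, which gives $M=\lfloor k/2\rfloor^D$ disjoint cubes of side two. Let $\chi(x)=(-1)^{x_1+\dots+x_D}$ and $a=2^{D+1}\eps\le1$. Under the first prior, $w=1$ on all cubes. Under the second, $w=1\pm a\chi$, with an independent fair sign for each cube. Elsewhere $w=0$.

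For admissible $m$, the sum of $\chi\log m$ over any cube is zero, since $r<D$. So in each cube there is a cell where $\log m$ does not have the strict sign of $w-1$, and there $|m-w|\ge a$. The distance to $\cM$ is therefore at least $a/2^{D+1}=\eps$. By \eqref{eq:poi}, the chi-squared divergence between the laws of the counts is
\[
\cosh(2^D\lambda a^2)^M-1\le\exp(4^DM\lambda^2a^4/2)-1 .
\]
Take $\lambda$ to be a small constant times $1/(a^2\sqrt M)$. Lemma \ref{lem:reduce} gives $n^*\ge ck^{D/2}/\eps^2$.

If $\eps^{-2\gamma}\ge k^r$, this already exceeds $(k^r/\eps^2)^{1-\gamma}$ for large $k$. We may thus assume from now on that $\log(1/\eps)=O(\log k)$. Fix an integer $J\ge4/\gamma$. In the rest of the proof, constants may depend on $D$ and $J$. Let $g$ be a large even integer with $g=O(\log k)$, to be chosen below, and put $L=2^g$.

\paragraph{Packing.}
Take a Ruzsa--Szemer\'edi graph with three parts of size $\lfloor k/(3g+3)\rfloor$. It has $k^{2-o(1)}$ triangles, and each edge lies in exactly one. Replace every vertex by $3g+3$ levels of the corresponding variable $X_1$, $X_2$ or $X_3$. On the levels belonging to each triangle, place a copy of the graph of Lemma \ref{lem:table} in Appendix \ref{app:table}. The copies are edge-disjoint. Every triangle of their union projects to a triangle of the Ruzsa--Szemer\'edi graph, and so lies in a single copy.

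Pair up the levels of $X_4,\dots,X_{r+1}$, which gives $\lfloor k/2\rfloor^{r-2}$ cubes, and mark one corner of each. (For $r=2$ there is one cube, with one corner.) Fix all remaining variables at their first level. A \emph{block} is the product of the triangles of one copy with one cube. There are $M=k^{r-o(1)}$ disjoint blocks, each with $O(g)$ cells.

In each block, give weights $x$ and $y$ to the cells \emph{in} and \emph{out} at the marked corner, and weight $1$ to all other cells. Outside the blocks the weight is zero. The pair $(x,y)$ may differ between blocks. We record two facts.

(i) \emph{If $x>0$ and $y=x^L$ in every block, then $w/\|w\|_1\in\cM$.} Fix the values of $X_4,\dots,X_{r+1}$. By Lemma \ref{lem:table}, the weights on each copy are a product of functions of its edges. Since the copies are edge-disjoint, these define three functions of pairs, which we set to zero on non-edges. Their product vanishes exactly off the triangles of the copies. So $w$ is a product of non-negative functions of at most $r$ coordinates.

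(ii) \emph{If $(x,y)=(1,0)$ in a block, then $\sum|w-m|\ge c/L$ over that block, for every admissible $m$.} Take the alternating sum of $\log m$ over the corners of the cube. This removes each term of $\log m$ that omits one of $X_4,\dots,X_{r+1}$. Every other term involves at most two of $X_1,X_2,X_3$. Lemma \ref{lem:table} therefore gives a linear relation among the values of $\log m$ on the block. The marked cell \emph{out} has coefficient $\pm1$, and the absolute values of the coefficients sum to at most $H=24\cdot2^{r-2}L$. Suppose that $|m-1|\le1/4H$ at all other cells of the block. Then $|\log m|\le1/2H$ at those cells, so $m\ge e^{-1/2}$ at the marked cell \emph{out}, where $w=0$. In either case the sum is at least $1/4H$.

\paragraph{Matching moments.}
Put $a=2(\log L)/L$ and $\beta=e^{-a}$, so that $\beta^L=L^{-2}\le a^2$. Define the polynomials
\[
E(\zeta)=\zeta\prod_{\substack{i\ge0,\ j\ge1\\ i+j\le J}}(\zeta-\beta^{i+Lj}),
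\qquad
Q(\zeta)=\prod_{i=0}^J\Big(1-\frac{E(\zeta)}{E(\beta^i)}\Big)=\sum_l\sigma_l\zeta^l .
\]
For large $g$, the roots of $E$ lie in $[0,1/4]$, and $\beta^i\ge3/4$ for $i\le J$. Hence $E(\beta^i)\ge2^{-\deg E}$. The degree of $Q$ and the sum $\sum_l|\sigma_l|$ are thus bounded by constants. Also $\sigma_0=1$, $Q$ vanishes at each $\beta^i$ with $i\le J$, and $Q$ equals $1$ at each root of $E$.

Let $(x_0,y_0)=(1,0)$, and let $(x_l,y_l)=(\beta^l,\beta^{Ll})$ for $l\ge1$. For $i+j\le J$,
\[
\sum_l\sigma_lx_l^iy_l^j=
\begin{cases}
Q(\beta^i)=0,& j=0,\\
Q(\beta^{i+Lj})-1=0,& j\ge1.
\end{cases}
\]
Let $\nu_0$ and $\nu_1$ be the normalized negative and positive parts of $\sum_l\sigma_l\delta_{(x_l,y_l)}$. They have the same moments up to degree $J$. The law $\nu_0$ is supported on the curve $y=x^L$, while $\nu_1$ gives mass at least $c$ to $(1,0)$. Define the two priors by drawing $(x,y)$ independently in each block, from $\nu_0$ or from $\nu_1$.

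By (i), the first prior lies in $\cM$. Under the second, for large $k$, a constant fraction of the blocks have $(x,y)=(1,0)$ with probability at least $0.99$. Since $M\le\|w\|_1\le CgM$, fact (ii) then gives distance at least $c_1/(gL)$ from $\cM$, for a constant $c_1>0$. Choose $g$ to be the largest even integer with $c_1/(g2^g)\ge\eps$. It is large when $\eps\le\eps_0$, and
\[
g=O(\log(1/\eps))=O(\log k),\qquad a=O\big(\eps\log^2(1/\eps)\big).
\]

\paragraph{Comparing the counts.}
In one block, only two counts depend on $(x,y)$. Take $\Poi(\lambda)\otimes\Poi(\lambda a^2)$ as the reference law, and put
\[
\xi=\big((x-1)/a,\ y/a^2-1\big).
\]
This vector is bounded by a constant on both supports. By \eqref{eq:poi}, the squared $L^2$ distance between the densities of the two mixtures is
\[
\iint e^{\lambda a^2\,\xi\cdot\xi'}\,d(\nu_1-\nu_0)\,d(\nu_1-\nu_0).
\]
Expand the exponential. The terms of degree at most $J$ vanish, so for $\lambda a^2\le1$ the expression is at most $C(\lambda a^2)^{J+1}$. Summing over blocks, the laws of all the counts are within total variation $CM(\lambda a^2)^{(J+1)/2}$. This is at most $0.1$ if $\lambda a^2=cM^{-2/(J+1)}$ with $c$ small. Lemma \ref{lem:reduce} now gives
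\[
n^*(\cM,\eps)>\frac{\lambda M}2\ge\frac{c\,M^{1-\gamma/2}}{\eps^2\log^4(1/\eps)}\ge\frac{k^{r(1-\gamma)}}{\eps^2}
\]
for $k\ge k_0$, which completes the proof. \qed

\section{A table with one steep constraint}\label{app:table}

The following is an explicit instance of the universality of three-way tables discovered by De Loera and Onn \cite{DO}.

\begin{lem}\label{lem:table}
Let $g\ge2$ be even, and let $L=2^g$. There is a tripartite graph with at most $3g+3$ vertices in each part and $6(3g+2)$ triangles, together with integers $z_t$ indexed by its triangles, such that:
\begin{enumerate}
\item a real function $\ell$ on the triangles is a sum of three functions, one of each edge of the triangle, if and only if $\sum_tz_t\ell(t)=0$;
\item $\sum_t|z_t|\le24L$, and there are two triangles, called \emph{in} and \emph{out}, with $z_{\rm in}=L$ and $z_{\rm out}=-1$.
\end{enumerate}
\end{lem}

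\begin{proof}
The three parts consist of \emph{points}, \emph{lines} and \emph{faces}. The points are the elements of $\mathbb Z_3$. The lines are the pairs $(i,j)$ with $i\in\mathbb Z_3$ and $0\le j\le g$. The line $(i,j)$ has tail $i$ and head $i+1$. The faces are
\[
f_{\rm in}=\{(i,0):i\in\mathbb Z_3\},\qquad
f_{\rm out}=\{(i,g):i\in\mathbb Z_3\},\qquad
f_{ij}=\{(i,j+1),(i+1,j),(i+2,j)\},
\]
for $i\in\mathbb Z_3$ and $0\le j<g$. Join each line to its two endpoints and to the faces containing it. Join each face to all three points.

The triangles are the triples $(v,e,f)$ with $v$ an endpoint of $e$ and $e\in f$. There are six for each face. Give such a triangle the sign $+$ if $v$ is the head of $e$, and $-$ otherwise. Let $\bar\ell(f)$ be the signed sum of $\ell$ over the six triangles of $f$.

We claim that $\ell=\ell_1(v,e)+\ell_2(e,f)+\ell_3(v,f)$ is solvable if and only if there is a function $\psi$ on lines with
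\begin{equation}\label{eq:faces}
\bar\ell(f)=\sum_{e\in f}\psi(e)\quad\text{for all }f .
\end{equation}
Given a solution, $\ell_2$ and $\ell_3$ cancel in the signed sum, and we take $\psi(e)=\ell_1(\text{head},e)-\ell_1(\text{tail},e)$. Conversely, put $\ell_1(\text{head},e)=\psi(e)$ and $\ell_1(\text{tail},e)=0$. The six triangles of a face are the sides of a hexagon whose corners are its points and lines, and their signs alternate around it. The function $\ell-\ell_1$ has alternating sum zero on these sides. It is therefore the sum of a function of the line and a function of the point, which define $\ell_2(\cdot,f)$ and $\ell_3(\cdot,f)$.

Put $s_j=\sum_i\psi(i,j)$. Equations \eqref{eq:faces} imply
\[
s_0=\bar\ell(f_{\rm in}),\qquad s_{j+1}+2s_j=\sum_i\bar\ell(f_{ij}),\qquad s_g=\bar\ell(f_{\rm out}).
\]
Since $g$ is even, it follows that
\begin{equation}\label{eq:z}
L\,\bar\ell(f_{\rm in})+\sum_{j=0}^{g-1}(-2)^{g-1-j}\sum_i\bar\ell(f_{ij})-\bar\ell(f_{\rm out})=0 .
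\end{equation}
Conversely, choose $\psi(\cdot,0)$ to satisfy the equation for $f_{\rm in}$, and let the equation for $f_{ij}$ define $\psi(i,j+1)$. The remaining equation, for $f_{\rm out}$, is then \eqref{eq:z}.

Let $z$ be the vector of coefficients in \eqref{eq:z}. Its $\ell_1$ norm is $6(L+3(L-1)+1)\le24L$. Take \emph{in} and \emph{out} to be triangles of sign $+$ in $f_{\rm in}$ and $f_{\rm out}$.
\end{proof}

\section{Some standard results}\label{app:tools}

\begin{enumerate}
\item \textbf{Chernoff bounds} \cite{Tropp}. Let $0<\eta\le1$. Consider $m$ i.i.d.\ positive semidefinite matrices of dimension at most $d$, with mean $I$ and norm at most $K$. Their average lies between $(1-\eta)I$ and $(1+\eta)I$, except with probability $2d\exp(-\eta^2m/3K)$. The average of $m$ i.i.d.\ variables in $[0,1]$ with mean at most $b$ is below $(1+\eta)b$, except with probability $\exp(-\eta^2mb/3)$.

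\item \textbf{Martingale inequality} \cite[Lemma 2.1]{vdG}. Let $(M_t)_{t\le1}$ be a real martingale with $M_0=0$, jumps at most $b$ in absolute value, and predictable quadratic variation at most $v$. Then $\Pr(\sup_tM_t\ge s)\le\exp\{-s^2/2(v+bs)\}$.

\item \textbf{Ruzsa--Szemer\'edi graphs} \cite{Behrend,RS}. For all large $m$ there is a tripartite graph with parts of size $m$, in which every edge lies in exactly one triangle, and which has at least $m^2\exp(-C\sqrt{\log m})$ triangles.
\end{enumerate}

\footnotesize
\begin{thebibliography}{99}

\bibitem{Darroch} J.~N. Darroch. Multiplicative and additive interaction in contingency tables. \emph{Biometrika}, 61:207--214, 1974.

\bibitem{Lancaster} H.~O. Lancaster. \emph{The Chi-Squared Distribution}. Wiley, 1969.

\bibitem{Streitberg} B.~Streitberg. Lancaster interactions revisited. \emph{Ann. Stat.}, 18:1878--1885, 1990.

\bibitem{SGB} D.~Sejdinovic, A.~Gretton, and W.~Bergsma. A kernel test for three-variable interactions. In \emph{NIPS}, 2013.

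\bibitem{Liu23} Z.~Liu, R.~L. Peach, P.~A.~M. Mediano, and M.~Barahona. Interaction measures, partition lattices and kernel tests for high-order interactions. In \emph{NeurIPS}, 2023.

\bibitem{Liu25} Z.~Liu, R.~L. Peach, and M.~Barahona. Permutation-free high-order interaction tests. In \emph{ICML}, 2025.

\bibitem{Guella} J.~C. Guella. On symmetric partition lattices and probability interactions. arXiv:2609.16264, 2026.

\bibitem{Bartlett} M.~S. Bartlett. Contingency table interactions. \emph{Suppl. J. R. Stat. Soc.}, 2:248--252, 1935.

\bibitem{Birch} M.~W. Birch. Maximum likelihood in three-way contingency tables. \emph{J. R. Stat. Soc. B}, 25:220--233, 1963.

\bibitem{Schneidman} E.~Schneidman, S.~Still, M.~J. Berry, and W.~Bialek. Network information and connected correlations. \emph{Phys. Rev. Lett.}, 91:238701, 2003.

\bibitem{FR} S.~E. Fienberg and A.~Rinaldo. Maximum likelihood estimation in log-linear models. \emph{Ann. Stat.}, 40:996--1023, 2012.

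\bibitem{Haberman} S.~J. Haberman. Log-linear models and frequency tables with small expected cell counts. \emph{Ann. Stat.}, 5:1148--1169, 1977.

\bibitem{Koehler} K.~J. Koehler. Goodness-of-fit tests for log-linear models in sparse contingency tables. \emph{J. Amer. Statist. Assoc.}, 81:483--493, 1986.

\bibitem{DS} P.~Diaconis and B.~Sturmfels. Algebraic algorithms for sampling from conditional distributions. \emph{Ann. Stat.}, 26:363--397, 1998.

\bibitem{DO} J.~A. De Loera and S.~Onn. Markov bases of three-way tables are arbitrarily complicated. \emph{J. Symbolic Comput.}, 41:173--181, 2006.

\bibitem{ADK} J.~Acharya, C.~Daskalakis, and G.~Kamath. Optimal testing for properties of distributions. In \emph{NIPS}, 2015.

\bibitem{DK} I.~Diakonikolas and D.~M. Kane. A new approach for testing properties of discrete distributions. In \emph{FOCS}, 2016.

\bibitem{CDKS} C.~L. Canonne, I.~Diakonikolas, D.~M. Kane, and A.~Stewart. Testing conditional independence of discrete distributions. In \emph{STOC}, 2018.

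\bibitem{Arora} V.~Arora, A.~Bhattacharyya, C.~L. Canonne, and J.~Q. Yang. Near-optimal degree testing for Bayes nets. In \emph{ISIT}, 2023.

\bibitem{DKW} C.~Daskalakis, G.~Kamath, and J.~Wright. Which distribution distances are sublinearly testable? In \emph{SODA}, 2018.

\bibitem{Portnoy} S.~Portnoy. Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. \emph{Ann. Stat.}, 16:356--366, 1988.

\bibitem{Stefanski} L.~A. Stefanski. Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Comm. Statist. Theory Methods}, 18:4335--4358, 1989.

\bibitem{SP} R.~D. Shah and J.~Peters. The hardness of conditional independence testing and the generalised covariance measure. \emph{Ann. Stat.}, 48:1514--1538, 2020.

\bibitem{Sutherland} D.~J. Sutherland.  Conditional independence is not (quite) pointwise testable. arXiv:2609.24221, 2026.

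\bibitem{DV} J.~Dunagan and S.~Vempala. Optimal outlier removal in high-dimensional spaces. \emph{J. Comput. System Sci.}, 68:335--373, 2004.

\bibitem{WY} D.~P. Woodruff and T.~Yasuda. High-dimensional geometric streaming in polynomial space. In \emph{FOCS}, 2022.

\bibitem{Paninski} L.~Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Trans. Inform. Theory}, 54:4750--4755, 2008.

\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12:389--434, 2012.

\bibitem{vdG} S.~van de Geer. Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes. \emph{Ann. Stat.}, 23:1779--1801, 1995.

\bibitem{Behrend} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci.}, 32:331--332, 1946.

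\bibitem{RS} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, pages 939--945, 1978.

\end{thebibliography}

\end{document}
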